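\documentclass[12pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\poly}{poly}

\begin{document}

\title{Linear two-query tests over large fields cannot have polynomial length and polynomially small error}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A locally testable code (LTC) has error $\epsilon$ if words that have almost no agreement with the code pass its test with probability less than $\epsilon$. The sliding scale conjecture asks for PCPs in which the length, the alphabet size and $1/\epsilon$ are all polynomial. We consider the same demand for two-query LTCs.

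We show that linear codes over large fields cannot meet it. If an $\F$-linear code of length $N$ with symbols in $\F^{O(1)}$ has a two-query tester of error $N^{-\Omega(1)}$, then its dimension $k$ satisfies $\log k\le(\log N)^{1-\Omega(1)}$. The code and the tester need no symmetry or other structure. We also rule out polynomial length and polynomially small error for two families of testers with longer answers:
\begin{itemize}
\item low-degree testers whose answers are polynomials of degree $N^{o(1)}$ in a bounded number of variables, for any linear global code;
\item Grassmann testers on any family of subspaces of dimension $N^{o(1)}$, over any finite field, including $\F_2$.
\end{itemize}
The proof is a polynomial method with multiplicities, and works in every characteristic.
\end{abstract}

\section{Introduction}

Let $\F$ be a finite field. A linear code with symbols in $\F^\ell$ is an $\F$-subspace $C\subseteq(\F^\ell)^N$. Its length is $N$, and we write $k$ for its dimension over $\F$. The agreement $\agr(u,v)$ of two words is the fraction of coordinates at which their symbols are equal. The code has distance $1-\alpha$ if distinct codewords have agreement at most $\alpha$. We always take $\alpha\ge1/N$, and logarithms are to base $2$.

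A {\em two-query tester} chooses two distinct coordinates and a predicate at random, without looking at the word, and applies the predicate to the two symbols. It must always accept a codeword. It is an {\em $(\eta,\epsilon)$-tester} if for every word $u$,
\[
\max_{v\in C}\agr(u,v)\le\eta\qquad\Longrightarrow\qquad\Pr[\text{the tester accepts }u]<\epsilon .
\]
We call $\epsilon$ the {\em error}. We will use $\eta=7\sqrt\alpha$, which is the scale of the Johnson bound. A larger $\eta$ asks more of the tester, so our lower bounds hold for it too.

Dinur and Kaufman~\cite{DK} proved that a tester with many distinct local views forces the rate of the code to be small. They hoped that this would lead to a general limitation on LTCs. For constant error there is none: LTCs of constant rate and distance exist~\cite{DELLM,PK}, even with two queries and $\ell=2$~\cite{FL}. We show that a strong limitation does appear when the error is small.

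\paragraph{Small error.}
The sliding scale conjecture~\cite{BGLR} asks for constant-query PCPs of polynomial length whose alphabet has size $\poly(1/\epsilon)$, for error $\epsilon$ down to an inverse polynomial. Its two-query form is the projection games conjecture~\cite{Mos}. Two-query PCPs of polynomial length and polynomially small error are known, but their alphabets have size $\exp(\poly(1/\epsilon))$~\cite{MR,DH,DM}. The tests inside them have the same defect. For example, the low-degree tests of~\cite{RS,AS} reach this error at polynomial length only by using polynomials of degree $N^{\Omega(1)}$.

For tests whose answers list values point by point, long answers are unavoidable~\cite{FK,DG}. Those arguments do not apply to algebraic answers, where a few coefficients describe polynomially many values. One could therefore hope to shorten the answers by replacing the Reed--Muller code with a better global code, or by choosing a better family of curves or subspaces. Our results rule this out for the following class of testers.

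Identify the codewords of $C$ with the linear forms $s$ on $\F^k$. Each coordinate $x$ then has a subspace $V_x\subseteq\F^k$, and the symbol of $s$ at $x$ is the restriction $s|_{V_x}$. Let $\K$ be the algebraic closure of $\F$. All varieties are affine varieties over $\K$.

\begin{definition}[The test-graph, algebraic testers]\label{def:alg}
The {\em test-graph} has the coordinates as vertices and one edge for each random choice of the tester, weighted by its probability. The tester is {\em $(w,D)$-algebraic} if one can choose the following.
\begin{itemize}
\item For each coordinate $x$, an irreducible variety $X_x\subseteq\K^k$ of dimension at most $w$ and degree at most $D$, whose linear span is $V_x\otimes\K$.
\item For each edge $e=\{x,y\}$, an irreducible variety $Z_e\subseteq X_x\cap X_y$, whose linear span is defined over $\F$, such that $e$ accepts $(s|_{V_x},s'|_{V_y})$ whenever the forms $s,s'$ agree on $Z_e$.
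\end{itemize}
\end{definition}

There are two main examples. First, {\em every} two-query tester of a linear code with symbols in $\F^\ell$ is $(\ell,1)$-algebraic. Take $X_x=V_x\otimes\K$ and $Z_e=(V_x\cap V_y)\otimes\K$. If $s,s'$ agree on $V_x\cap V_y$, then a single form restricts to both symbols, so the tester accepts them.

Second, suppose that each symbol is a polynomial of degree at most $d$ in at most $w$ variables, and that the tester compares two symbols at a point or along an affine subspace. Then the symbol of $s$ at $x$ is $s\circ\phi_x$ for a polynomial map $\phi_x$ into $\K^k$. The closure of the image of $\phi_x$ has degree at most $d^w$, by B\'ezout's inequality. So such a {\em low-degree tester} is $(w,d^w)$-algebraic, whatever the global code is.

\subsection{Our results}

Our first theorem covers all linear codes whose symbols consist of a bounded number of field elements. When $|\F|=N^{\Theta(1)}$, this is the same as having an alphabet of polynomial size.

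\begin{theorem}\label{thm:linear}
For every $\ell\ge1$ and $0<c<1$ there is $\gamma>0$ such that the following holds over every finite field $\F$. If a linear code $C\subseteq(\F^\ell)^N$ of dimension $k$ and distance $1-\alpha$ has a two-query $(7\sqrt\alpha,N^{-c})$-tester, then
\[
\log k=O_{\ell,c}\big((\log N)^{1-\gamma}\big).
\]
\end{theorem}

In particular, the length is at least $\exp(\Omega((\log k)^{1+\gamma}))$. Theorem~\ref{thm:linear} is the case $D=1$ of our main theorem.

\begin{theorem}\label{thm:main}
For every $w\ge1$ and $0<c<1$ there is $\gamma>0$ such that the following holds for all integers $1\le D\le N$. If a linear code of length $N$, dimension $k$ and distance $1-\alpha$ has a $(w,D)$-algebraic $(7\sqrt\alpha,N^{-c})$-tester, then
\[
\log k=O_{w,c}\big((\log N)^{1-\gamma}(\log 2D)^{\gamma}\big).
\]
\end{theorem}

Thus a low-degree tester with polynomial length and polynomially small error must use degree $N^{\Omega(1)}$, as the classical ones do.

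Over small fields, the standard test with short answers is the Grassmann test~\cite{KMS,MZ}. Call a tester a {\em Grassmann tester} if there is an integer $u$ with the following property. Each edge $e=\{x,y\}$ compares the two symbols on a $u$-dimensional subspace $U_e\subseteq V_x\cap V_y$, and for a random edge at any given $x$, the space $U_e$ is uniform among the $u$-dimensional subspaces of $V_x$. The family $\{V_x\}$ is arbitrary.

\begin{theorem}\label{thm:grass}
For every $0<c<1$ there is $\delta>0$ such that the following holds for all large $N$ and every finite field. If a linear code of length $N$ and distance $1-\alpha$, with $\dim V_x\le N^\delta$ for all $x$, has a Grassmann $(7\sqrt\alpha,N^{-c})$-tester, then its dimension is less than $N^c$.
\end{theorem}

\paragraph{The idea.}
Suppose that each $X_x$ is a line, and that it meets its neighbors in many distinct points. Let $h(d)$ be the dimension of the space of polynomials of degree at most $d$ on the union of the lines. Since $h(d)\le N(d+1)$, there is a small $d$ for which $h(2d+1)$ is not much larger than $h(d)$.

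Partition the lines into sets of small rank. We can find nearly $h(d)$ sets $S_1,S_2,\ldots$ and polynomials $f_1,f_2,\ldots$ of degree $d$, such that $f_i$ vanishes on the earlier sets but not on $S_i$. The square $f_i^2$ vanishes to second order at the points of the earlier sets. Hence a relation $\sum_if_i^2s_i=0$ with linear forms $s_i$ forces its first form to vanish on the {\em neighbors} of the corresponding set. Comparing dimensions, some $S_i$ has a neighborhood of small rank.

We repeat this with the neighborhoods in place of the sets. The sets cannot keep growing by polynomial factors, so we reach sets of small rank that contain a noticeable fraction of their own edges. Writing different codewords on these sets fools the tester.

\paragraph{Extensions.}
The testers may have arbitrary weights and predicates. The geometric statement behind the theorems does not mention testing. In Section~\ref{sec:tanner} we use it to bound the dimension of Tanner codes with Reed--Solomon local codes on strong expanders.

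\paragraph{Improvements.}
Section~\ref{sec:improve} discusses how far the results could go.
\begin{itemize}
\item The dependence on $D$ cannot be removed, since degree $N^{\Omega(1)}$ does allow polynomial length and polynomially small error.
\item We do not treat three or more queries, non-linear codes, or arbitrary testers over small fields. Our theorems concern codes, and they do not disprove the projection games conjecture for PCPs.
\end{itemize}

\paragraph{Related work.}
Ben-Sasson, Goldreich and Sudan~\cite{BGS} showed that linear two-query LTCs with $\ell=1$ and constant distance have bounded dimension. Kol and Raz~\cite{KR} treated affine two-query tests, and Bhattacharyya and Gopi~\cite{BG} treated affine-invariant codes. Density arguments such as those of~\cite{DK} save a fixed power of the density, which at best gives $k\le N^{1-\Omega(1)}$. We know of no earlier superpolynomial length bound in the generality of Theorem~\ref{thm:linear}. Recent constructions on high-dimensional expanders~\cite{DLZ,BMVY,DOV} give very short codes and proofs, but they do not reach polynomially small error with short answers.

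Using derivatives to pass from points to the lines through them comes from the proofs of the joints theorem~\cite{GK,KSS,Qui}. High-order vanishing is the basis of the method of multiplicities~\cite{DKSS}. Propagating such vanishing along chains of curves resembles Nadel's argument for Fano varieties~\cite{Nad}. Dvir and Gopi~\cite{DvG} used the polynomial method to relate rich lines to dimension over $\mathbb C$. Finding a scale of slow growth by the pigeonhole principle is a standard device. Our step from a set of small rank to its neighborhood combines these ideas.

\section{Dense configurations break into sets of small rank}\label{sec:core}

This section contains the main argument. We use two standard facts. The first is B\'ezout's inequality~\cite{Hei} together with Krull's principal ideal theorem. The second is due to Chardin~\cite{Cha}.

\begin{fact}\label{fact:ag}
Let $Y\subseteq\K^k$ be an irreducible variety of dimension $r$ and degree $\Delta$, and let $d\ge1$.
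\begin{enumerate}
\item If a polynomial $f$ of degree at most $d$ does not vanish identically on $Y$, then the irreducible components of $Y\cap\{f=0\}$ have dimension $r-1$, and their degrees sum to at most $d\Delta$.
\item The restrictions to $Y$ of the polynomials of degree at most $d$ form a space of dimension at most $\Delta\binom{d+r}{r}\le\Delta(d+1)^r$.
\end{enumerate}
\end{fact}

From now on, ``vanishes on'' means ``vanishes identically on''. For $p\in Y$, let $\m_p$ be the ideal of $p$ in the coordinate ring $\K[Y]$. We need the following well-known bound on orders of vanishing.

\begin{lemma}\label{lem:order}
Let $Y$ be irreducible and let $p\in Y$. Let $s$ be a polynomial of degree at most $d$ that does not vanish on $Y$, and let $g$ be a polynomial with $g(p)\ne0$. If $\mu>d\deg Y$, then $gs\notin\m_p^\mu$.
\end{lemma}
\begin{proof}
This is clear if $s(p)\ne0$, which includes the case where $Y$ is a point. So assume $s(p)=0$.

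If $\dim Y\ge2$, the components of $Y\cap\{s=0\}$ have positive dimension, so a general hyperplane $H$ through $p$ contains none of them. Replace $Y$ by a component of $Y\cap H$ through $p$. The dimension drops by one and the degree does not grow. Also, $s$ does not vanish on the new variety, since otherwise that variety would be one of the components avoided by $H$. Membership in $\m_p^\mu$ is preserved by restriction. We may therefore assume that $Y$ is a curve.

On the smooth projective model of $Y$, the function $s$ has at most $d\deg Y$ poles, and hence at most that many zeros, counted with multiplicity. So at a point above $p$ the order of $gs$ is at most $d\deg Y$. Every element of $\m_p^\mu$ has order at least $\mu$ there.
\end{proof}

\begin{definition}[Configurations, dense vertices]
A {\em configuration} is a finite multigraph with no loops or isolated vertices, whose edges have positive weights summing to $1$. Each vertex $x$ carries an irreducible variety $Y_x\subseteq\K^k$, and each edge $e=\{x,y\}$ carries an irreducible variety $Z_e\subseteq Y_x\cap Y_y$.

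Let $\vol(x)$ be the weight of the edges at $x$. For a set $S$ of vertices, let $\vol(S)=\sum_{x\in S}\vol(x)$, and let $\wt(S)$ be the weight of the edges inside $S$. The total volume is $2$. Let $h_S(d)$ be the dimension of the space of restrictions to $\bigcup_{x\in S}Y_x$ of the polynomials of degree at most $d$.

A vertex $x$ is {\em $(B,\theta)$-dense} if the following holds for every polynomial $f$ of degree at most $B$ that does not vanish on $Y_x$: the edges $e$ at $x$ such that $f$ vanishes on $Z_e$ weigh at most $\theta\vol(x)$.
\end{definition}

Note that $h_S(d)$ is monotone in $S$ and in $d$, and subadditive in $S$. Also, $h_S(1)$ bounds the dimension of the linear span of $\bigcup_{x\in S}Y_x$.

\begin{theorem}\label{thm:core}
Let $0<c<1$, $t=\lceil4/c\rceil$ and $\theta=4^{-t}/8$, and let $N$ be large in terms of $c$. Let $n\ge16t/c$ and $b\ge2$ be integers, let $B=b^{(3n)^t}$, and let $R\le N^{c/8}$. Consider a configuration on at most $N$ vertices in which
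\begin{enumerate}
\item $\deg Y_x<b$ and $h_{\{x\}}(B)\le R$ for every $x$, and
\item the vertices that are not $(B,\theta)$-dense have total volume at most $1/8$.
\end{enumerate}
Then there are disjoint sets of vertices $T_1,T_2,\ldots$ such that
\[
h_{T_i}(1)\le2RN^{2t/n}\quad\text{for all }i,\qquad\text{and}\qquad\sum_i\wt(T_i)\ge N^{-c}.
\]
\end{theorem}

Call a nonempty set $T$ {\em tight} if $h_T(1)\le2RN^{2t/n}$ and $\wt(T)\ge4N^{-c}\vol(T)$. Take a maximal family of disjoint tight sets. If its total volume is at least $1/4$, the theorem holds. We assume that it is less than $1/4$ and derive a contradiction.

Delete the vertices of this family, the vertices that are not dense, and the vertices of volume less than $1/(8N)$. The deleted volume is at most $1/2$. So the remaining set $U$ has $\wt(U)\ge1/2$, and it contains no tight set.

Regard each edge inside $U$ as two opposite {\em arcs}, each with the weight of the edge. For $A\subseteq U$, let $\inn(A)$ be the weight of the arcs whose head is in $A$. For $0\le j\le t$ put
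\[
\theta_j=4^{j-t},\qquad v_j=\frac{N^{jc/2}}{8N},\qquad R_j=RN^{2j/n}.
\]
Define degrees by $B_t=1$ and $B_j=(2bB_{j+1})^n$. Then $R_j\le N^{c/4}$. Since $2b\le b^2$, downward induction gives $B_j\le b^{(3n)^{t-j}}\le B$.

A {\em $j$-cell} is a set $S\subseteq U$ with $\vol(S)\ge v_j$ and $h_S(B_j)\le R_j$.

\begin{lemma}\label{lem:cell}
For $0\le j\le t$, every $A\subseteq U$ with $\inn(A)\ge\theta_j$ contains a $j$-cell.
\end{lemma}

The theorem follows at once from this lemma, whose proof takes up the rest of the section.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
We have $\inn(U)=2\wt(U)\ge\theta_t$, so $U$ contains a $t$-cell. Its volume is at least $v_t\ge N/8>2$, which is impossible.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cell}}

We use induction on $j$. Every single vertex of $U$ is a $0$-cell, which settles $j=0$. Assume the lemma for some $j<t$, and let $A\subseteq U$ have $\inn(A)\ge\theta_{j+1}=4\theta_j$.

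Fix a maximal family of disjoint $j$-cells, and call its members simply {\em cells}. The set $A'$ of vertices of $U$ that lie in no cell has $\inn(A')<\theta_j$, by the induction hypothesis. Reversing arcs, we see that the arcs with tail in $A'$ also weigh less than $\theta_j$. Hence the arcs that go from a cell into $A$ weigh at least $3\theta_j$.

We prune these arcs by the procedure in Figure~\ref{fig:prune}. It maintains a set $P$ of tails and a set $Q$ of heads, which may overlap. An arc is {\em live} if its tail is in $P$ and its head is in $Q$. For a cell $S$ and a polynomial $f$, write
\[
S[f]=\{y\in S\cap P:\ f\text{ does not vanish on }Y_y\}.
\]

\begin{figure}[h]
\centering\fbox{\begin{minipage}{5.5in}
Start with $P$ equal to the union of the cells and $Q=A$. Apply the following rules until none applies.
\begin{enumerate}
\item[(a)] If the live arcs leaving $y\in P$ weigh less than $2\theta\vol(y)$, remove $y$ from $P$.
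\item[(b)] If the live arcs entering $z\in Q$ weigh less than $2\theta\vol(z)$, remove $z$ from $Q$.
\item[(c)] If a cell $S$ and a polynomial $f$ of degree at most $B_j$ satisfy $0<\vol(S[f])<2\theta\vol(S)/R_j$, remove $S[f]$ from $P$.
\end{enumerate}
\end{minipage}}
\caption{\label{fig:prune}The pruning procedure}
\end{figure}

Rules (a) and (b) each destroy live arcs of total weight at most $4\theta$. Each use of rule (c) on $S$ lowers $h_{S\cap P}(B_j)$, so it is used at most $R_j$ times on $S$. It therefore also destroys weight at most $4\theta$ in total. Since $12\theta=\frac32\theta_0<3\theta_j$, some arcs are still live at the end. From now on $P$ and $Q$ denote the final sets.

\begin{claim}\label{claim:PQ}
For $d\le B$ we have $h_Q(d)\le h_P(d)$.
\end{claim}
\begin{proof}
Suppose that $f$ has degree at most $d$ and vanishes on $Y_y$ for all $y\in P$. Then it vanishes on $Z_e$ for every live arc $e$. The live arcs entering any $z\in Q$ weigh at least $2\theta\vol(z)$, and $z$ is dense. So $f$ vanishes on $Y_z$.
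\end{proof}

Let $\Gamma(S,f)\subseteq Q$ be the set of heads of those live arcs $e$ for which the tail is in $S[f]$ and $f$ does not vanish on $Z_e$. The next claim is the central step.

\begin{claim}\label{claim:rank}
There are a cell $S$ and a polynomial $f$ of degree at most $B_j$ such that $S[f]\ne\emptyset$ and $h_{\Gamma(S,f)}(B_{j+1})\le R_{j+1}$.
\end{claim}
\begin{proof}
Put $\mu=bB_{j+1}$, so that $B_j=(2\mu)^n$. We have $h_Q(1)\ge1$ and $h_Q(B_j)\le NR\le N^2$. Hence some $d\in\{1,2\mu,\ldots,(2\mu)^{n-1}\}$ satisfies
\begin{equation}\label{eq:slow}
h_Q(2\mu d)\le N^{2/n}\,h_Q(d).
\end{equation}

Choose pairs $(S_1,f_1),(S_2,f_2),\ldots$ for as long as possible, subject to three conditions. Each $S_i$ is a cell and each $f_i$ has degree at most $d$. The set $S_i[f_i]$ is nonempty. Finally, $S_{i'}[f_i]=\emptyset$ for all $i'<i$.

The chosen cells are distinct, so the process stops, say after $r$ pairs. At that point, a polynomial of degree at most $d$ that vanishes on $Y_y$ for all $y\in P\cap(S_1\cup\cdots\cup S_r)$ vanishes on $Y_y$ for all $y\in P$. With Claim~\ref{claim:PQ} this gives
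\begin{equation}\label{eq:many}
h_Q(d)\le h_P(d)\le rR_j .
\end{equation}

Write $\Gamma_i=\Gamma(S_i,f_i)$. Choose a space $E_i$ of polynomials of degree at most $B_{j+1}$, of dimension $h_{\Gamma_i}(B_{j+1})$, in which no nonzero element vanishes on $\bigcup_{z\in\Gamma_i}Y_z$. We show that the linear map
\[
E_1\oplus\cdots\oplus E_r\ni(s_1,\ldots,s_r)\ \longmapsto\ \sum_i f_i^{\mu}s_i\ \text{ restricted to }\ \bigcup_{z\in Q}Y_z
\]
is injective.

Take a nonzero element of the kernel, and let $i$ be the first index with $s_i\ne0$. There is a vertex $z\in\Gamma_i$ such that $s_i$ does not vanish on $Y_z$. By the definition of $\Gamma_i$, there are a live arc $e$ from some $y\in S_i\cap P$ to $z$ and a point $p\in Z_e$ with $f_i(p)\ne0$. Since $p\in Y_y$, we have $f_{i'}(p)=0$ for all $i'>i$. The point $p$ also lies on $Y_z$, and in $\K[Y_z]$ we get
\[
f_i^\mu s_i=-\sum_{i'>i}f_{i'}^\mu s_{i'}\in\m_p^\mu .
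\]
This contradicts Lemma~\ref{lem:order}, because $\mu>B_{j+1}\deg Y_z$. So the map is injective.

The polynomials in its image have degree at most $\mu d+B_{j+1}\le2\mu d$. By \eqref{eq:slow} and \eqref{eq:many},
\[
\sum_{i=1}^r h_{\Gamma_i}(B_{j+1})\le h_Q(2\mu d)\le N^{2/n}\,rR_j=rR_{j+1}.
\]
Some pair $(S_i,f_i)$ is therefore as required.
\end{proof}

Fix $S$ and $f$ from Claim~\ref{claim:rank}, and put $\Gamma=\Gamma(S,f)\subseteq A$. It remains to show that $\Gamma$ is large.

\begin{claim}
We have $\vol(\Gamma)\ge v_{j+1}$.
\end{claim}
\begin{proof}
Since rule (c) does not apply, $\vol(S[f])\ge2\theta v_jN^{-c/4}$. The live arcs leaving a vertex $y\in S[f]$ weigh at least $2\theta\vol(y)$. As $y$ is dense, those for which $f$ vanishes on $Z_e$ weigh at most $\theta\vol(y)$. The other live arcs from $y$ end in $\Gamma$. Each edge gives only two arcs, so the set $T=S[f]\cup\Gamma$ satisfies
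\[
\wt(T)\ge\tfrac12\,\theta\vol(S[f]).
\]
Also, $h_T(1)\le R_j+R_{j+1}\le2RN^{2t/n}$. But $T\subseteq U$ is not tight, so $\vol(T)>N^c\wt(T)/4$. Therefore
\[
\vol(\Gamma)\ge\Big(\frac{\theta N^c}{8}-1\Big)\vol(S[f])\ge\Big(\frac{\theta N^c}{8}-1\Big)\,2\theta N^{-c/4}\,v_j\ge N^{c/2}v_j ,
\]
where the last step uses that $N$ is large in terms of $c$.
\end{proof}

Thus $\Gamma$ is a $(j+1)$-cell contained in $A$, which completes the induction.\qed

\section{Algebraic testers cannot have polynomially small error}\label{sec:alg}

We now prove Theorem~\ref{thm:main}, which we restate.

\medskip
\noindent{\bf Theorem~\ref{thm:main}.} {\em For every $w\ge1$ and $0<c<1$ there is $\gamma>0$ such that the following holds for all integers $1\le D\le N$. If a linear code of length $N$, dimension $k$ and distance $1-\alpha$ has a $(w,D)$-algebraic $(7\sqrt\alpha,N^{-c})$-tester, then $\log k=O_{w,c}((\log N)^{1-\gamma}(\log 2D)^{\gamma})$.}
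\medskip

Two lemmas connect it to Section~\ref{sec:core}. The first finds a dense configuration inside any algebraic tester.

\begin{lemma}\label{lem:refine}
Let $0<\theta<1$, let $M\ge2$ be an integer, and put $b_*=(2D)^{M^{2w}}$. The test-graph of a $(w,D)$-algebraic tester has a set of edges of total probability at least
\[
\tfrac12\big(\theta/(16b_*)\big)^{2w}
\]
with the following property. For some integer $2\le b\le b_*$, these edges, with rescaled weights and the same varieties $Z_e$, form a configuration in which
\begin{enumerate}
\item every $Y_x$ has dimension at most $w$ and degree less than $b$, and
\item the vertices that are not $(b^{M-1},\theta)$-dense have volume at most $1/8$.
\end{enumerate}
\end{lemma}

The second lemma turns sets of small rank into a word that fools the tester.

\begin{lemma}\label{lem:word}
Consider an algebraic tester of a code of distance $1-\alpha$. Let $T_1,T_2,\ldots$ be disjoint sets of coordinates. For each $i$, let $E_i$ be a set of edges inside $T_i$ whose varieties $Z_e$ together span a space of dimension at most $\rho$. If $k\ge\rho+\log N$, then some word passes all the tests in $\bigcup_iE_i$ and has agreement at most $7\sqrt\alpha$ with every codeword.
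\end{lemma}

We first deduce the theorem, and then prove the lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $t$ and $\theta$ be the constants of Theorem~\ref{thm:core} for $c/2$. Put
\[
L=\log N,\qquad\Lambda=\log2D,\qquad\gamma=\frac1{t(2w+1)+1},\qquad n=\big\lceil(L/\Lambda)^\gamma\big\rceil .
\]
All implied constants depend only on $w$ and $c$. Since $L/n\le L^{1-\gamma}\Lambda^\gamma$ and $\log L=O(L^{1-\gamma})$, it suffices to prove that $\log k=O(L/n+\log L)$.

By Fact~\ref{fact:ag}, $\dim V_x\le D(w+1)$, so $k\le N^2(w+1)$. This is enough when $n$ is bounded. We may therefore assume that $n$, and hence $N$, is larger than a suitable constant.

Apply Lemma~\ref{lem:refine} with $M=(3n)^t+1$, and put $B=b^{M-1}$. By Fact~\ref{fact:ag}, every vertex has
\[
h_{\{x\}}(B)\le b(B+1)^w\le R,\qquad\text{where }R=b_*^{1+Mw}.
\]
The choice of $n$ gives
\[
\log R=(1+Mw)M^{2w}\Lambda=O\big(n^{t(2w+1)}\Lambda\big)=O(L/n).
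\]
In the same way, the edges of the configuration have total probability $2^{-O(L/n)}$. Since $n$ is large, this probability is at least $N^{-c/2}$, and we also have $R\le N^{c/16}$ and $n\ge32t/c$.

Theorem~\ref{thm:core}, applied with $c/2$, now gives disjoint sets $T_i$. Let $E_i$ consist of the edges of the configuration inside $T_i$. These edges have total probability at least $N^{-c}$ under the original tester. The varieties $Z_e$ with $e\in E_i$ span a space of dimension at most
\[
\rho=2RN^{2t/n}=2^{O(L/n)}.
\]
If $k\ge\rho+L$, the word given by Lemma~\ref{lem:word} contradicts the assumption on the tester. So $k<\rho+L$, as required.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:refine}}

Pass to a bipartite subgraph that has at least half of the weight. Start with $Y_x=X_x$ and $b=D+1$. Whenever edges are discarded, we rescale the weights and drop isolated vertices.

Suppose that the vertices that are not $(b^{M-1},\theta)$-dense have volume more than $1/8$. Then on one of the two sides they have volume more than $1/16$. For each such vertex $x$ on that side, choose a polynomial $f$ that witnesses the failure of density. By Fact~\ref{fact:ag}, the variety $Y_x\cap\{f=0\}$ has fewer than $b^M$ components. Each has degree less than $b^M$ and dimension less than that of $Y_x$.

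Every $Z_e$ is irreducible. So if $e$ is an edge at $x$ and $f$ vanishes on $Z_e$, then $Z_e$ lies in one of these components. Hence one component contains $Z_e$ for edges at $x$ of weight at least $\theta\vol(x)/b^M$. Make it the new $Y_x$, and keep these edges. Discard all edges that were not kept at any such $x$, and replace $b$ by $b^M$.

This round keeps at least a $\theta/(16b^M)$ fraction of the weight, in terms of the old $b$. It lowers the maximum dimension on the chosen side, and it does not raise the maximum dimension on the other side. A vertex whose variety is a point is always dense. So the process stops after at most $2w$ rounds, and $b\le b_*$ throughout.\qed

\subsection{Proof of Lemma~\ref{lem:word}}

Add singletons so that the sets $T_i$ cover all coordinates, and let $g=\lceil\sqrt\alpha N\rceil\le2\sqrt\alpha N$. We partition the coordinates into {\em pieces}. Each $T_i$ with more than $g$ elements is cut into at most $2|T_i|/g$ pieces of size at most $g$. The other sets are kept whole and grouped into pieces of size at most $2g$, all but one of which have size more than $g$. The number of pieces is at most $2N/g+1\le3/\sqrt\alpha$.

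We assign a linear form to each piece. If the piece was cut from $T_i$, we require its form to vanish on $Z_e$ for all $e\in E_i$. The span of these varieties is defined over $\F$ and has dimension at most $\rho$. So at least $2^{k-\rho}\ge N$ forms over $\F$ are available for each piece, and we can choose all the forms to be distinct. At each coordinate, write the symbol of the form assigned to its piece.

Let $e\in E_i$. If $T_i$ was kept whole, the two ends of $e$ use the same form. Otherwise both forms vanish on $Z_e$. In either case the test accepts.

A codeword equals the form of at most one piece, and that piece has at most $2g$ coordinates. On any other piece, the codeword agrees with our word in at most $\alpha N$ coordinates. The agreement is therefore at most
\begin{equation}\label{eq:agree}
\frac{2g}{N}+\frac{3}{\sqrt\alpha}\cdot\alpha\le7\sqrt\alpha .
\end{equation}
This proves the lemma.\qed

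\section{Grassmann testers cannot have polynomially small error}

In this section the spaces $V_x$ may have large dimension, so Lemma~\ref{lem:refine} is of no use. Instead, density holds from the start.

\begin{lemma}\label{lem:grass}
Let $V$ be a finite-dimensional space over $\F$. Let $f$ be a polynomial over $\K$ of degree at most $B$ that does not vanish on $V\otimes\K$. If $W$ is a uniformly random $u$-dimensional subspace of $V$, then $f$ vanishes on $W\otimes\K$ with probability at most $4B/|\F|^u$.
\end{lemma}
\begin{proof}
The bound is trivial for $u=0$. Otherwise, let $\F'\subseteq\K$ be the extension of $\F$ of degree $u$, with basis $\lambda_1,\ldots,\lambda_u$. Choose $v_1,\ldots,v_u\in V$ independently and uniformly. The point $\sum_i\lambda_iv_i$ is uniform in $V\otimes\F'$. By the Schwartz--Zippel lemma, it is a zero of $f$ with probability at most $B/|\F|^u$.

The vectors $v_i$ are linearly independent with probability at least $\prod_{i\ge1}(1-2^{-i})>1/4$. Conditioned on this event, their span is distributed as $W$.
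\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grass}]
Suppose that $k\ge N^c$. Take $t$ and $\theta$ from Theorem~\ref{thm:core} for $c/2$, and let $n=\lceil32t/c\rceil$ and $b=2$. Then $B=2^{(3n)^t}$ depends only on $c$.

First suppose that $|\F|^u\ge4B/\theta$. Put $Y_x=V_x\otimes\K$ and $Z_e=U_e\otimes\K$. Each $Y_x$ has degree $1$, and each vertex is $(B,\theta)$-dense by Lemma~\ref{lem:grass}. For small enough $\delta$,
\[
h_{\{x\}}(B)\le(N^\delta+1)^B\le N^{c/16}.
\]
Theorem~\ref{thm:core} gives disjoint sets with $h_{T_i}(1)\le2N^{c/8}$ that contain edges of total weight at least $N^{-c/2}$. By Lemma~\ref{lem:word}, some word passes these tests and has agreement at most $7\sqrt\alpha$ with every codeword. This is a contradiction.

Now suppose that $|\F|^u<4B/\theta$. Partition the coordinates into at most $3/\sqrt\alpha$ pieces of size at most $\lceil\sqrt\alpha N\rceil$, and give each piece an independent uniformly random form. Each test accepts with probability at least $|\F|^{-u}$. Two of the forms coincide with probability at most $N^22^{-k}$. So some choice of distinct forms is accepted with probability at least $\theta/(4B)-N^22^{-k}\ge N^{-c}$. The bound \eqref{eq:agree} applies to this word, and we again have a contradiction.
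\end{proof}

\section{How far can the bounds be pushed?}\label{sec:improve}

\subsection{Polynomial degree is enough}

Consider polynomials of degree $d=\lfloor|\F|^{1/2}\rfloor$ on $\F^3$, encoded by their restrictions to all affine planes. Here $N=\Theta(|\F|^3)$ and $k=\Theta(N^{1/2})$. A nonzero polynomial vanishes on at most $d$ planes, so $\alpha=d/N$.

The plane-versus-plane tester is $(2,d^2)$-algebraic. Raz and Safra~\cite{RS} proved that, for an absolute constant $\beta>0$, acceptance probability $\epsilon\ge(d/|\F|)^\beta$ implies agreement $\Omega(\epsilon)$ with a codeword. So this is a $(7\sqrt\alpha,N^{-c})$-tester for some $c>0$. The conclusion $D\ge N^{\Omega(1)}$ that Theorem~\ref{thm:main} gives for codes of polynomial length is thus optimal, up to the constant in the exponent. We do not know the best bound on $k$ when $D$ is constant.

\subsection{Expansion alone limits the dimension}\label{sec:tanner}

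We used the tester only to exclude sets of small rank that keep many of their edges. Spectral expansion excludes such sets as well. This gives a bound for codes that need not be testable at all.

\begin{proposition}
For every $0<c<1$ there is $\delta>0$ such that the following holds for all large $N$. Let $G$ be a $\Delta$-regular graph on $N$ vertices with $\Delta\ge N^c$, whose normalized second eigenvalue is at most $\lambda=N^{-c}$. At each vertex, assign distinct evaluation points in $\F$ to the incident edges. Let $C$ consist of the labelings of the edges by $\F$ that are given, at every vertex, by a polynomial of degree at most $N^\delta$. Then $\dim C\le N^{c/2}$.
\end{proposition}
\begin{proof}
Put $D=\lfloor N^\delta\rfloor<\Delta$ and $k=\dim C$. The local polynomial of a codeword $s$ at $x$ is $s\circ\phi_x$, for a map $\phi_x:\K\to\K^k$ of degree at most $D$ with coefficients in $\F^k$. Let $Y_x$ be the closure of its image. Let $Z_e$ be the image of the evaluation point of $e$, which is the same at both ends of $e$.

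Apply Theorem~\ref{thm:core} with $c/2$, with $b=D+1$ and with the least allowed $n$. A polynomial of degree at most $B$ that does not vanish on $Y_x$ pulls back to a nonzero univariate polynomial of degree at most $BD$. So for small $\delta$, every vertex is dense and $h_{\{x\}}(B)\le BD+1\le N^{c/16}$. We obtain a nonempty set $T$ with $h_T(1)\le N^{c/2}$ and $2\wt(T)/\vol(T)\ge N^{-c/2}$.

Suppose that $k>N^{c/2}$. Then some nonzero codeword has the zero polynomial at every vertex of $T$. Let $A$ be the set of vertices at which its polynomial is nonzero. At least a $1-D/\Delta$ fraction of the edges at each vertex of $A$ lead into $A$. The expander mixing lemma gives $1-D/\Delta\le|A|/N+\lambda$, and hence $|T|/N\le D/\Delta+\lambda$. Applying the mixing lemma to $T$, we get
\[
2\wt(T)/\vol(T)\le D/\Delta+2\lambda<N^{-c/2},
\]
which is a contradiction.
\end{proof}

\subsection{Small fields and more queries}

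Two cases are outside our method. The first is an arbitrary tester of an $\F_2$-linear code with symbols of $\Theta(\log N)$ bits. The compared subspaces need not be dense in $V_x$, and Lemma~\ref{lem:refine} loses too much when $w$ is this large.

The second is a tester with three or more queries. It can impose a relation such as $a+b+c=0$ on three symbols, no two of which share any information. Then there is no curve along which to measure multiplicities.

Whether either kind of tester allows polynomial length, polynomial alphabet and polynomially small error remains open.

\end{document}
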